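\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\Pm}{\mathcal P^-}
\newcommand{\Pp}{\mathcal P^+}
\newcommand{\cS}{\mathcal S}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Free Boundaries of Stochastic Differential Games with Reflection: Regularity without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}\hskip4mm
We study the boundary of the stopping region of a zero-sum stochastic differential game with reflection, that is, the free boundary of the obstacle problem for a parabolic Isaacs equation. The game is autonomous and of American type, and both players control a nondegenerate volatility. No convexity, concavity or differentiability of the Hamiltonian is assumed. Wherever the obstacle is a smooth strict supersolution, we prove a dichotomy at every free boundary point. Either the free boundary is a $C^{1,\alpha}$ hypersurface near the point, or the stopping region leaves a ball of radius $r$ around it within time $Cr^{1+\alpha}$. It follows that, for almost every time, the free boundary in $\R^n$ has locally finite area and is $C^{1,\alpha}$ outside a closed set of dimension at most $n-1-\alpha$. In two space dimensions it has no singular point at all, except for a set of times of Hausdorff dimension less than one. We also prove smooth fit in time and space, and a generic regularity theorem for the stationary problem.

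\section{\large Introduction}

Fleming and Souganidis \cite{FS} showed that the value functions of a zero-sum stochastic differential game are viscosity solutions of Isaacs equations. El Karoui, Kapoudjian, Pardoux, Peng and Quenez \cite{EK} introduced reflected backward stochastic differential equations (RBSDEs) and related them to optimal stopping and to obstacle problems. Buckdahn and Li \cite{BL} brought the two theories together. They proved that the value functions of a game whose payoff is given by an RBSDE are the unique viscosity solutions of obstacle problems for Isaacs equations.

This identifies the value. The decision to stop, however, is governed by the set on which the value equals the obstacle, and one would like to know what the boundary of this set looks like.

For the Laplace and heat operators much is known. Caffarelli \cite{C77} proved the dichotomy between regular and singular free boundary points, and Caffarelli and Friedman \cite{CF} proved the continuity of the time derivative. Monneau \cite{Mo} showed that planar free boundaries generically have no singular points. Figalli, Ros-Oton and Serra \cite{FRS1,FRS2} extended this to dimension four, and proved that the three-dimensional Stefan problem is regular at almost every time. Caffarelli's theory has been carried over to \emph{convex} fully nonlinear operators, see Lee \cite{Lee}, Figalli and Shahgholian \cite{FSh}, Savin and Yu \cite{SY}, and Audrito and Kukuljan \cite{AK}. A convex operator corresponds to a single player who both controls and stops.

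In a game convexity is lost, and it enters those proofs at three places. It gives second derivative estimates. It shows that blow-up limits are convex, which is how they are classified. It also makes the solution a strict subsolution of its own linearized equation, which is the usual barrier for directional monotonicity. For Isaacs operators even the first of these properties is false: solutions need not be $C^{1,1}$ in dimension five \cite{NV}, nor $C^2$ in dimension four \cite{Four}, and their singular sets can be large \cite{Chu}. Partial interior regularity is known under additional structure, see \cite{GH}.

In this paper we show that the free boundary nevertheless has a regularity theory. Our main result is a dichotomy which does not rest on a classification of blow-ups (Theorem 3.1): near a point which is not regular, the stopping region disappears at a superlinear rate. From it we obtain partial regularity at almost every time in all dimensions, and full regularity at almost every time in the plane (Theorem 3.2). As far as we know, these are the first results of this kind for general Isaacs operators. We do not know of the planar statement even for Bellman operators.

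The proof has two new elements. The first is that a sup-convolution of the solution is a \emph{strict} subsolution on its positivity set, with a gain large enough to absorb translations of the coefficients (Proposition 3.1). This replaces the barrier provided by convexity. Sup-convolutions go back to Lasry and Lions \cite{LL}, and the gain is a nonsmooth form of Bernstein's computation for $|Du|^2$. The second is an alternative at each scale around a singular point. Either the later solution dominates a larger family of translates of the present one (Lemma 6.1), or the contact set almost fills a hyperplane and the solution becomes flatter (Proposition 5.2).

Several ideas are borrowed. The enlargement of a family of monotonicity directions is due to Caffarelli \cite{C87}. Improvement of flatness by compactness follows De Silva \cite{DS} and, near a quadratic profile, Savin and Yu \cite{SY}. The argument of Lemma 4.3 is the one used near a fixed boundary by Shahgholian and Uraltseva \cite{SU}. The passage from a superlinear clearing rate to generic regularity is that of \cite{Mo,FRS1}.

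Unlike \cite{BL}, we assume that the diffusion is nondegenerate and that the data do not depend on time. The exponent $\alpha$ is not explicit. For $n\ge3$ we do not prove that the singular set is empty at almost every time.

Section 2 collects the known estimates which we use. Section 3 describes the game and states the main results. Section 4 treats smooth fit and blow-ups. Regular points are studied in Section 5, singular points in Section 6, and the size of the singular set in Section 7. The estimate for sup-convolutions is proved in Appendix I, and a boundary expansion in Appendix II.

\section{\large Preliminaries}

Let $n\ge2$ and $0<\lambda\le\Lambda$. A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda$. The letters $c,C$ denote positive universal constants unless another dependence is stated. We put
$$Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^2,t_0],\qquad Q_r=Q_r(0,0).$$
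All equations are understood in the viscosity sense \cite{CIL}. As usual, parabolic inequalities remain valid on the top of a cylinder.

For a symmetric matrix $M$, let $\|M\|$ be its operator norm. Let $\M^-(M)$ and $\M^+(M)$ be the infimum and the supremum of $\tr(AM)$ over $\lambda I\le A\le\Lambda I$. We consider operators $G(x,y,p,M)$ such that, for some $L\ge0$,

\medskip
(A1) $\M^-(M-M')\le G(x,y,p,M)-G(x,y,p,M')\le\M^+(M-M')$;

\smallskip
(A2) $|G(x,y,p,M)-G(x',y',p',M)|\le L\big(|x-x'|(1+\|M\|)+|y-y'|+|p-p'|\big)$.

\medskip
\noindent We also write
$$\Pm w=w_t-\M^-(D^2w)+L(|Dw|+|w|),\qquad \Pp w=w_t-\M^+(D^2w)-L(|Dw|+|w|).$$

The first two lemmas are the Krylov--Safonov estimates and the interior gradient estimate; see \cite{Wa,CKS}.

\begin{lemma}\label{ks}
Let $L\le1$ and $K\ge0$.

{\rm(i)} If $w\ge0$ and $\Pm w\ge-K$ in $Q_2$, then $\|w\|_{L^{p_0}(Q_1(0,-1))}\le C(w(0,0)+K)$ for a universal $p_0>0$. Moreover, a lower semicontinuous $w\ge0$ with $\Pm w\ge0$ which vanishes at a point of its domain vanishes along every path from that point on which $t$ strictly decreases.

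{\rm(ii)} If $\Pp w\le K$ in $Q_1$, then $\sup_{Q_{3/4}}w\le C_p(\|w^+\|_{L^p(Q_1)}+K)$ for every $p>0$.

{\rm(iii)} If $\Pm w\ge-K$ and $\Pp w\le K$ in $Q_1$, then $w$ is H\"older continuous in $Q_{1/2}$, with a universal exponent and norm at most $C(\sup|w|+K)$.
\end{lemma}

Parts (i) and (ii) combine as follows. If $w\ge0$, $\Pm w\ge-K$ and $\Pp(w-m)^+\le K$ in $Q_2$, with $m\ge0$, then
\begin{equation}\label{har}
\sup_{B_{1/2}}w(\cdot,-1)\le C\big(w(0,0)+m+K\big).
\end{equation}

\begin{lemma}\label{c1a}
Let $L\le1$ and $w_t=G(x,w,Dw,D^2w)$ in $Q_1$. Then, for a universal $\alpha_0>0$,
$$\|Dw\|_{C^{\alpha_0}(Q_{1/2})}\le C\big(1+\sup|w|+\sup|G(\cdot,0,0,0)|\big).$$
\end{lemma}

On a flat boundary there is a second order expansion, and no convexity is needed for it. This goes back to Krylov \cite{Kr}; see also \cite{SS}. We recall the proof in Appendix II.

\begin{lemma}\label{bdry}
Let $F=F(M)$ satisfy {\rm(A1)} and $F(0)=0$. Let $w$ be continuous in $Q_{1/2}\cap\{x_n\ge0\}$, with $|w|\le1$, $w=0$ on $\{x_n=0\}$ and $w_t=F(D^2w)$ for $x_n>0$. Then there is a polynomial $P(x)=x_n(m+\zeta\cdot x)$ with $F(D^2P)=0$ and $|m|+|\zeta|\le C$ such that
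$$|w-P|\le Cr^{2+\alpha_1}\quad\text{in }Q_r\cap\{x_n\ge0\},\qquad r\le1/2,$$
where $\alpha_1\in(0,1)$ is universal.
\end{lemma}

The last lemma is needed only in Section 7.

\begin{lemma}\label{c2a}
Let $F=F(M)$ satisfy {\rm(A1)}, and suppose that $F$ is convex or that $n=2$. Then solutions of $F(D^2w)=0$ satisfy interior $C^{2,\alpha}$ estimates with universal constants. Each pure second derivative $w_{ee}$ is constant near any point where it has a local minimum.
\end{lemma}

For convex $F$ this is the Evans--Krylov theorem together with $\M^-(D^2w_{ee})\le0$; see \cite[Chapters 5, 6]{CC}. For $n=2$ the estimate is Nirenberg's \cite{Ni}. If $F$ is smooth, $w_e$ solves a linear uniformly elliptic equation, so $(\partial_1w_e,-\partial_2w_e)$ is quasiregular with universal distortion. This passes to general $F$ by approximation, and a nonconstant quasiregular map is open; see \cite{AIM}.

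\section{\large Stochastic Differential Games with Reflection and Their Free Boundaries}

Let $\Pi_1,\Pi_2$ be compact metric spaces and $B$ a Brownian motion. Given a pair of controls $\pi=(\pi^1,\pi^2)$, the state process and the payoff starting at time $s$ are given by
\begin{align*}
dX_r&=b(X_r,\pi_r)dr+\sigma(X_r,\pi_r)dB_r, & X_s&=x,\\
-dY_r&=f(X_r,Y_r,Z_r,\pi_r)dr+dK_r-Z_rdB_r, & Y_T&=h(X_T).
\end{align*}
Here $Y_r\ge h(X_r)$, and $K$ is continuous, nondecreasing, and grows only when $Y_r=h(X_r)$. The lower value $W(s,x)$ is the essential infimum, over nonanticipative strategies of the second player, of the essential supremum of $Y_s$ over the controls of the first. Its Hamiltonian is
$$H(x,y,p,M)=\sup_{\pi^1}\inf_{\pi^2}\Big\{\tfrac12\tr(\sigma\sigma^T(x,\pi)M)+p\cdot b(x,\pi)+f(x,y,p\,\sigma(x,\pi),\pi)\Big\}.$$
Everything below applies equally to the upper value. We make the following assumptions.

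\medskip
(H3.1) The functions $b,\sigma,f$ are continuous, and Lipschitz in $(x,y,z)$ uniformly in $\pi$. The function $h$ is Lipschitz.

\smallskip
(H3.2) $O\subset\R^n$ is an open set on which $\lambda I\le\frac12\sigma\sigma^T\le\Lambda I$ for all $\pi$, $h$ is locally $C^{2,1}$, and $H(x,h,Dh,D^2h)<0$.

\begin{remark}\rm
The last inequality is the usual nondegeneracy condition for obstacle problems. Where $h$ is smooth and $H(x,h,Dh,D^2h)>0$, the value does not touch the obstacle before $T$. So, where $h$ is smooth, the inequality excludes only the zero set of this function. Kinks of $h$ outside $O$ are allowed.
\end{remark}

By \cite[Section 3 and Theorems 4.1, 5.1]{BL}, $W$ is deterministic, continuous and Lipschitz in $x$. It solves
$$\min\{W-h,\,-W_s-H(x,W,DW,D^2W)\}=0,\qquad W(T,\cdot)=h,$$
and this problem has a comparison principle among functions of linear growth. Since $W(T-\delta,\cdot)\ge h$, comparison shows that $W$ is nonincreasing in $s$.

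From now on $t$ is the time to maturity, and
$$u(x,t)=W(T-t,x)-h(x).$$
Then $u(\cdot,0)=0$, $u$ is nondecreasing in $t$, and in $O\times(0,T)$
\begin{equation}\label{eq}
\min\{u,\ u_t-G(x,u,Du,D^2u)\}=0,
\end{equation}
where $G(x,y,p,M)=H(x,y+h,p+Dh,M+D^2h)$. As $u$ is Lipschitz in $x$, we may truncate $G$ for large $|p|$. It then satisfies (A1), and (A2) on compact subsets of $O$. Moreover, $G(x,0,0,0)<0$.

Let $\Gamma$ be the boundary of $\{u>0\}$ in $O\times(0,T)$, and put
$$\tau(x)=\inf\{t\in(0,T):u(x,t)>0\},\qquad\inf\emptyset=T.$$

\begin{definition}
A point $(x_0,t_0)\in\Gamma$ is regular if, along some sequence $r\to0$, the functions $r^{-2}u(x_0+rx,t_0+r^2t)$ converge uniformly in $Q_1$ to a positive multiple of $(x\cdot\nu)_+^2$, for a unit vector $\nu$. Otherwise it is singular. We denote by $\Sigma$ the set of singular points, and by $\Gamma_t,\Sigma_t\subset O$ the sections of $\Gamma,\Sigma$ at time $t$.
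\end{definition}

We can now state our main results.

\begin{theorem}\label{main}
Assume {\rm(H3.1)} and {\rm(H3.2)}. There is a universal $\alpha\in(0,1)$ such that the following holds.

{\rm(i)} $u\in C^1(O\times(0,T))$. The set $\Gamma$ is the graph of $\tau$ over the open set $\{x\in O:0<\tau(x)<T\}$, and $\tau$ is locally Lipschitz there.

{\rm(ii)} The regular points form an open subset of $\Gamma$. If $(x_0,t_0)$ is regular, then near $x_0$, and for $t$ near $t_0$, the set $\{u(\cdot,t)>0\}$ is the region above a $C^{1,\alpha}$ graph, with norm bounded uniformly in $t$.

{\rm(iii)} For every compact $E\subset\Gamma$ there are $C_E,r_E>0$ such that, for all $(x_0,t_0)\in E\cap\Sigma$,
\begin{equation}\label{clear}
\tau(x)\le t_0+C_E|x-x_0|^{1+\alpha},\qquad|x-x_0|\le r_E.
\end{equation}
\end{theorem}

\begin{theorem}\label{size}
Assume {\rm(H3.1)} and {\rm(H3.2)}.

{\rm(i)} For almost every $t$, the set $\Gamma_t$ has locally finite $\mathcal H^{n-1}$ measure in $O$, and $\dim_{\mathcal H}\Sigma_t\le n-1-\alpha$.

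{\rm(ii)} If $n=2$, then $\dim_{\mathcal H}\{t:\Sigma_t\ne\emptyset\}\le1/(1+\alpha)$. In particular, for almost every $t$ the whole of $\Gamma_t$ is locally a $C^{1,\alpha}$ curve.

{\rm(iii)} If $n\ge3$ and $H$ is convex in $M$, then $\dim_{\mathcal H}\Sigma_t\le n-2-\alpha$ for almost every $t$.
\end{theorem}

Our basic tool is the following estimate, proved in Appendix I. For a continuous function $u$ which is $A$-Lipschitz in $x$, and for $\gamma>0$ and $\xi\in\R^n$, put
$$u^{\gamma,\xi}(x,t)=\max_y\Big\{u(y,t)-\frac{|y-x-\xi|^2}{2\gamma}\Big\}.$$
The maximum is taken over a fixed closed ball. Maximizers lie within $2A\gamma$ of $x+\xi$, and we only consider points for which they are interior.

\begin{proposition}\label{key}
Let $G$ satisfy {\rm(A1)}, {\rm(A2)}, and let $U$ be a continuous supersolution of $U_t=G(x,U,DU,D^2U)$. Suppose that $u$ is a subsolution of this equation near the maximizers.

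{\rm(i)} If $\xi=0$ or $L=0$, then $\Pm(U-u^{\gamma,\xi})\ge-C_{A,L}\gamma$. Letting $\gamma\to0$, we have $\Pm(U-u(\cdot+\xi,\cdot))\ge0$ on any open set where $u(\cdot+\xi,\cdot)$ is a subsolution.

{\rm(ii)} Suppose that $u$ is nondecreasing in $t$, and that $G(y,u(y,t),p,0)\le-\frac12$ at the maximizers for all $|p|\le2A$. There is a universal $c_*>0$ such that, if $L(|\xi|/\gamma+A+A^2)\le c_*$, then
$$\Pm(U-u^{\gamma,\xi})\ge c_*\gamma.$$
\end{proposition}

If $u$ solves \eqref{eq}, it is a supersolution everywhere. It is a subsolution near the maximizers at every point where $u^{\gamma,\xi}>0$.

\section{\large Isaacs Equation with Obstacle: Smooth Fit and Blow-ups}

In this section we prove Theorem \ref{main}(i). By a \emph{solution} we mean a continuous viscosity solution of \eqref{eq}, for some $G$ satisfying (A1) and (A2), which is locally Lipschitz in $x$ and nondecreasing in $t$.

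For $z=(x_0,t_0)$ and $\mu=-G(x_0,0,0,0)$, we put
$$u_{z,r}(x,t)=\frac{u(x_0+rx,t_0+r^2t)}{\mu r^2}.$$
This is a solution for the operator $\mu^{-1}G(x_0+rx,\mu r^2y,\mu rp,\mu M)$, which equals $-1$ at $(0,0,0,0)$. The constants $\lambda,\Lambda$ are unchanged. For $r\le1$, $L$ is replaced by $Lr\max(1,1/\mu)$.

\begin{lemma}\label{time}
Let $u$ be a bounded solution in $Q_1$, with $L\le1$. Then
$$0\le u_t\le C\sup_{x\in B_1}\operatorname*{osc}_{t}u(x,t)\quad\text{in }Q_{3/4}.$$
In $\{u>0\}$ the derivative $u_t$ is continuous and $\Pp u_t\le0\le\Pm u_t$.
\end{lemma}

\begin{proof}
Let $w=u-u(\cdot,\cdot-s)\ge0$. By Proposition \ref{key}(i), $\Pp w\le0$ in $\{u>0\}$. Elsewhere $w$ takes its minimum value $0$, so this inequality holds everywhere. The integral of $w$ over $B_1\times(-1+s,0)$ is at most $s|B_1|\sup_x\operatorname{osc}_tu$. The bound on $u_t$ now follows from Lemma \ref{ks}(ii).

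On compact subsets of $\{u>0\}$ we also have $\Pm w\ge0$ for small $s$. Lemma \ref{ks}(iii), applied to $w/s$, gives the second assertion.
\end{proof}

\begin{lemma}\label{growth}
Let $u$ be a solution in $Q_R$, with $G(0,0,0,0)=-1$ and $L(1+R^2)$ smaller than a universal constant.

{\rm(i)} If $(x_1,t_1)\in\overline{\{u>0\}}$ and $\overline{Q_r(x_1,t_1)}\subset Q_R$, then $\max_{\overline{B_r(x_1)}}u(\cdot,t_1)\ge cr^2$.

{\rm(ii)} Suppose that $u_t\le N$ and that $u$ has a zero in $Q_{R/50}$. Let $d(z)$ be the least $r\ge0$ such that $\overline{Q_r(z)}$ contains a zero of $u$. Then $u\le C_Nd^2$ and $|Du|\le C_Nd$ in $Q_{R/50}$, and $\|Du\|_{C^{\alpha_0}(Q_{R/50})}\le C_{N,R}$.
\end{lemma}

\begin{proof}
We have $\Pm u\ge-2$ everywhere and $\Pp u\le-\frac12$ in $\{u>0\}$. Hence $\Pp u\le0$ everywhere.

(i) We may assume that $u(x_1,t_1)>0$ and that $u\le r^2$ in $Q_r(x_1,t_1)$. The function $u-c(|x-x_1|^2+t_1-t)$ has a positive maximum on the closed cylinder. For small $c$, the inequality $\Pp u\le-\frac12$ forces this maximum onto the parabolic boundary. Thus $u\ge cr^2$ at some point, and monotonicity in $t$ gives the claim.

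(ii) Apply \eqref{har} on a cylinder of radius $8d(z)$ whose top is centered at a nearest zero. Together with $0\le u_t\le N$, it gives $u\le C_Nd(z)^2$ in $Q_{d(z)}(z)$. In this cylinder $u_t=G$. By Lemma \ref{c1a}, $|Du|\le C_Nd(z)$ and $[Du]_{\alpha_0}\le C_Nd(z)^{1-\alpha_0}$ in $Q_{d(z)/2}(z)$. These two bounds imply the H\"older estimate.
\end{proof}

This yields a compactness property. Consider solutions $u_k$ in $Q_{R_k}$, with $R_k\to\infty$, $L_k\to0$, $G_k(0,0,0,0)=-1$, uniformly bounded time derivatives, and a zero in $\overline{Q_1}$. A subsequence converges locally uniformly, together with the spatial gradients, to a solution in $\R^n\times(-\infty,0]$. The limit operator has the form $F(M)$, with $F(0)=-1$.

\begin{proposition}\label{fit}
The function $u$ of Section 3 belongs to $C^1(O\times(0,T))$, and $u_t>0$ in $\{u>0\}$.
\end{proposition}

\begin{proof}
By Lemmas \ref{time} and \ref{growth}, $Du$ is continuous and $u_t$ is locally bounded. It remains to prove that $u_t\to0$ at each $z_*\in\Gamma$. Suppose not. Choose $z_k\to z_*$ in $\{u>0\}$ along which $u_t$ tends to its upper limit at $z_*$.

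A subsequence of $u_{z_k,d(z_k)}$ converges to a solution $v$, and by Lemma \ref{ks}(iii) the time derivatives converge locally uniformly in $Q_1$. Thus $v_t\le m$ everywhere, where $m=v_t(0,0)>0$. The strong minimum principle gives $v_t=m$ in $Q_1$, so $v(0,0)\ge m>0$.

We apply the same principle in $\{v>0\}$, going down vertical segments. It shows that
$$v(x,t)=(v(x,0)+mt)_+\quad\text{for $x$ near $0$ and all }t\le0.$$
This function is differentiable in $x$ at time $t=-v(x,0)/m$ only if $Dv(x,0)=0$. Hence $v=v(0,0)+mt$ near the origin. The equation then gives $m=F(0)=-1$, a contradiction.

Now let $u(x,t)>0$. Since $u(x,0)=0$, there is $t'<t$ with $u(x,t')>0$ and $u_t(x,t')>0$. The strong minimum principle gives $u_t(x,t)>0$.
\end{proof}

\begin{definition}
A solution is normalized if $G(0,0,0,0)=-1$ and $0\in\partial\{u(\cdot,0)>0\}$. We denote by $\cS(\varepsilon)$ the class of normalized solutions in $Q_{1/\varepsilon}$ with $L\le\varepsilon^2$ and $u_t\le\varepsilon$. A global solution is a time-independent solution on $\R^n$ which has a zero, for an operator $F(M)$ with $F(0)=-1$.
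\end{definition}

The class $\cS(\varepsilon)$ is preserved by $u\mapsto u_{0,r}$ for $r\le1$. By Lemma \ref{growth}(i) and Proposition \ref{fit}, for every compact $E\subset\Gamma$ and every $\varepsilon>0$,
\begin{equation}\label{enter}
u_{z,r}\in\cS(\varepsilon)\quad\text{for all }z\in E\text{ and all small }r,\text{ uniformly in }z.
\end{equation}
If $u_k\in\cS(\varepsilon_k)$ and $\varepsilon_k\to0$, then a subsequence converges to a global solution $v$. By Lemma \ref{growth}(i), $0\in\partial\{v>0\}$. By Proposition \ref{key}(i), the derivatives of a global solution satisfy $\M^-(D^2v_e)\le0\le\M^+(D^2v_e)$ in $\{v>0\}$.

Suppose that $G(0,0,0,0)=-1$. For a unit vector $\nu$, let $c(\nu)$ be the number with $G(0,0,0,2c(\nu)\nu\otimes\nu)=0$. It lies between $1/(2\Lambda)$ and $1/(2\lambda)$. We put
$$q_{\nu,a}(x)=c(\nu)(x\cdot\nu-a)^2,\qquad q^+_{\nu,a}(x)=c(\nu)(x\cdot\nu-a)_+^2.$$

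\begin{lemma}\label{half}
A global solution $v$ which vanishes on $\{x_n\le0\}$ is either $0$ or $q^+_{e_n,a}$ for some $a\ge0$.
\end{lemma}

\begin{proof}
Let $e\perp e_n$ and $m=\sup_{x_n>0}v_e/x_n$. This is finite by Lemma \ref{growth}(ii). Suppose that $m>0$. For each point of a maximizing sequence, rescale about its projection on $\{x_n=0\}$ by its distance to that plane. In the limit we get a global solution $\bar v$ with $\bar v_e\le mx_n$ for $x_n>0$, and with equality at $e_n$.

As $D\bar v(e_n)\ne0$, we have $\bar v(e_n)>0$. By the strong minimum principle, $\bar v_e=mx_n$ on the component of $\{\bar v>0\}$ containing $e_n$. The gradient vanishes on the boundary of this component, so the component contains the whole line $e_n+\R e$. On this line $\bar v$ is affine with slope $m$, which contradicts $\bar v\ge0$.

Thus $v_e\le0$ for all $e\perp e_n$, and $v$ depends only on $x_n$. Where $v>0$ the equation reads $v''=2c(e_n)$, and the claim follows.
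\end{proof}

The next lemma shows that a comparison with translates which is strict away from the contact set extends up to that set.

\begin{lemma}\label{trans}
There are universal $\theta,c_0\in(0,1)$ and $C_0$ with the following property. Let $u\in\cS(c_0)$, and let $U\ge0$ be a continuous supersolution of $U_t=G$ in $Q_1$. Let $0<\gamma\le c_0$, $|\xi|\le c_0$ and $L|\xi|\le c_0\gamma$. Suppose that
$$U-u(\cdot+\xi,\cdot)\ge\begin{cases}-c_0\gamma&\text{in }Q_1,\\ C_0\gamma&\text{in }Q_1\cap\{u\ge\theta\}.\end{cases}$$
Then $U\ge u(\cdot+\xi,\cdot)$ in $Q_{1/2}$.
\end{lemma}

\begin{proof}
In $Q_3$, $u$ and the H\"older norm of $Du$ are universally bounded. Let $V=u^{\gamma,\xi}$ and $w=U-V$. We have
$$0\le V(x,t)-u(x+\xi,t)\le\frac\gamma2\sup_{B_{Cc_0}(x)}|Du(\cdot,t)|^2.$$
Since $u\ge0$, we have $|Du|\le C\theta^{\alpha_0/(1+\alpha_0)}$ on $Q_1\cap\{u<\theta\}$. Given $c_1>0$, we can therefore take $C_0$ large and $\theta,c_0$ small so that $w\ge-c_1\gamma/4$ in $Q_1$. For small $c_0$, Proposition \ref{key}(ii) gives $\Pm w\ge c_*\gamma$ in $\{V>0\}$.

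Suppose that $w(x_1,t_1)<0$ at a point of $Q_{1/2}$. The function
$$w+c_1\gamma(|x-x_1|^2+t_1-t)$$
is nonnegative on the parabolic boundary of $Q_{1/2}(x_1,t_1)$, so it has a negative minimum inside. At this minimum $V>U\ge0$, and hence $c_*\gamma\le Cc_1\gamma$. This is false for a small universal $c_1$. Therefore $U\ge V\ge u(\cdot+\xi,\cdot)$ in $Q_{1/2}$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}(i).}
Fix a compact $E\subset\Gamma$ and a small $r_0$. For $z\in E$ put $\bar u=u_{z,r_0}$, which belongs to $\cS(c_0)$, and $U_s=\bar u(\cdot,\cdot+s)$.

In the original variables, the sets $Q_1\cap\{\bar u\ge\theta\}$ all lie in one compact subset of $\{u>0\}$. By Proposition \ref{fit} there is $m>0$, independent of $z$, such that for small $s$
\begin{equation}\label{speed}
U_s\ge\bar u\ \text{ in }Q_1,\qquad U_s\ge\bar u+ms\ \text{ in }Q_1\cap\{\bar u\ge\theta\}.
\end{equation}
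Apply Lemma \ref{trans} with $\gamma=ms/(2C_0)$. We obtain $c_E>0$, depending also on $u$ and $r_0$, such that for all small $s$
\begin{equation}\label{cone}
U_s(x,t)\ge\bar u(x+\xi,t),\qquad(x,t)\in Q_{1/2},\quad|\xi|\le c_Es.
\end{equation}

Recall that $0\in\partial\{\bar u(\cdot,0)>0\}$. It follows from \eqref{cone} that $\bar u(x,s)>0$ and $\bar u(x,-s)=0$ for $|x|<c_Es$. Hence $z$ lies on the graph of $\tau$, and $\tau$ is Lipschitz at that point, uniformly over $E$. Conversely, $(x,\tau(x))\in\Gamma$ whenever $0<\tau(x)<T$. The $C^1$ regularity of $u$ was proved in Proposition \ref{fit}. \qed

\section{\large Regular Points: Flatness Theorem}

In this section we study solutions close to one of the profiles $q^+_{\nu,a}$ or $q_{\nu,a}$. In the second case we need the contact set to be nearly dense in the hyperplane.

\begin{definition}
A normalized solution in $Q_1$ is $\eta$-divided if there is a unit vector $e$ such that $|u-q_{e,0}|\le\eta$ in $Q_1$, and every point of $B_{1/2}\cap\{x\cdot e=0\}$ is within distance $\eta$ of a zero of $u(\cdot,-\eta)$.
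\end{definition}

Put $\alpha_2=\alpha_1/2$. We fix a universal $\rho\in(0,1/8)$ such that $2C\rho^{\alpha_1}\le\rho^{\alpha_2}$, where $C$ is the constant of Lemma \ref{bdry}.

\begin{proposition}\label{one}
There is a universal $\beta_0>0$ with the following property. Let $u$ be a normalized solution in $Q_1$, with $|u-q^+_{\nu,a}|\le\beta\le\beta_0$ and $L\le\beta^2$. Then there are $\nu',a'$ with $|\nu-\nu'|+|a-a'|\le C\beta$ and
$$|u-q^+_{\nu',a'}|\le\rho^{2+\alpha_2}\beta\quad\text{in }Q_\rho.$$
\end{proposition}

\begin{proposition}\label{two}
There is a universal $\eta>0$ with the following property. Let $u$ be an $\eta$-divided normalized solution in $Q_1$ for which the origin is singular. Suppose that $|u-q_{\nu,a}|\le\beta\le\eta$ and $L\le\beta^2$. Then there are $\nu',a'$ with
$$|u-q_{\nu',a'}|\le\rho^{2+\alpha_2}\beta\quad\text{in }Q_\rho.$$
\end{proposition}

We begin with a barrier.

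\begin{lemma}\label{wall}
There is a universal $K$ with the following property. Let $u$ be a solution in $Q_1$, with $G(0,0,0,0)=-1$ and $L\le\beta\le1/(4K)$. Let $I$ be a closed interval or half-line which meets $[-\frac1{10},\frac1{10}]$ and has length at least $3K\beta$. Let $I'$ be obtained from $I$ by moving each finite endpoint inward by $K\beta$. If
$$u\le c(e_n)\dist(x_n,I)^2+\beta\quad\text{in }Q_1,$$
then $u\le c(e_n)\dist(x_n,I')^2$ in $Q_{1/2}$.
\end{lemma}

\begin{proof}
Take a smooth $\chi\ge0$ which equals $0$ in $Q_{1/2}$ and $1$ outside $Q_{3/4}$, and put
$$\psi=(1-K\beta)c(e_n)\dist(x_n,I')^2+\beta\chi.$$
Since $(1-K\beta)(d+K\beta)^2\ge d^2$ for $0\le d\le\frac{11}{10}$, we have $u\le\psi$ outside $Q_{3/4}$.

Suppose that $u-\psi$ has a positive maximum. Then $u>0$ at that point. Also, $\dist(x_n,I')^2$ is touched there from above by a quadratic polynomial with Hessian $2e_n\otimes e_n$. The subsolution inequality gives
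$$-C\beta\le C(L+\beta)-2\lambda c(e_n)K\beta,$$
which is false for large $K$. Hence $u\le\psi$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{one}.}
Take a sequence of counterexamples $u_k$ with $\beta_k\to0$. After a rotation, $\nu=e_n$. Since $u_k(0,0)=0$, Lemma \ref{growth}(i) gives $a_k\to0$. Write $c_k$ for the constant $c(e_n)$ associated with $G_k$, and put
\begin{equation}\label{lin}
v_k=\frac{u_k-c_k(x_n-a_k)^2}{\beta_k},\qquad
F_k(M)=\frac{G_k(0,0,0,2c_ke_n\otimes e_n+\beta_kM)}{\beta_k}.
\end{equation}
The operators $F_k$ satisfy (A1) and vanish at $0$. Along a subsequence they converge to some $\tilde F$.

In $\{x_n\ge a_k\}$ we have $|v_k|\le1$ and $\Pm v_k\ge-C\beta_k$. We also have $\Pp v_k\le C\beta_k$ where $u_k>0$, in particular for $x_n\ge a_k+C\sqrt{\beta_k}$.

On the plane $\{x_n=a_k\}$ we have $v_k\ge0$. The usual exterior sphere barrier therefore gives $v_k\ge-C(x_n-a_k)$ in $Q_{3/4}\cap\{x_n\ge a_k\}$. In the other direction, Lemma \ref{wall} gives
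$$u_k\le c_k(x_n-a_k+K\beta_k)_+^2\quad\text{in }Q_{1/2}.$$
Thus $v_k\le C(x_n-a_k)+C\beta_k$ above the plane, and $u_k\le C\beta_k^2$ below it.

By Lemma \ref{ks}(iii) and these bounds, a subsequence of $v_k$ converges uniformly in the upper part of $Q_{1/2}$, up to the plane. The limit $v$ vanishes on $\{x_n=0\}$. Because $L_k/\beta_k\to0$, it solves $v_t=\tilde F(D^2v)$ for $x_n>0$. Let $P=x_n(m+\zeta\cdot x)$ be the polynomial given by Lemma \ref{bdry}.

Completing the square, we have
\begin{equation}\label{square}
c_k(x_n-a_k)^2+\beta_kP=\tilde c_k(x\cdot\nu_k'-a_k')^2+o(\beta_k),
\end{equation}
with $|\nu_k'-e_n|+|a_k'-a_k|\le C\beta_k$. As $\tilde F(D^2P)=0$, we get $G_k(0,0,0,2\tilde c_k\nu_k'\otimes\nu_k')=o(\beta_k)$. Hence $\tilde c_k=c(\nu_k')+o(\beta_k)$. It follows that
$$|u_k-q^+_{\nu_k',a_k'}|\le C\rho^{2+\alpha_1}\beta_k+o(\beta_k)\quad\text{in }Q_\rho.$$
By the choice of $\rho$, this is a contradiction for large $k$. \qed

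\begin{corollary}\label{flat}
Let $u$ be a normalized solution in $Q_1$, with $L\le\beta_0^2$ and $|u-q^+_{\nu,a}|\le\beta_0$. Then there is $\bar\nu$, with $|\bar\nu-\nu|\le C\beta_0$, such that
$$|u-q^+_{\bar\nu,0}|\le C\beta_0r^{2+\alpha_2}\quad\text{in }Q_r,\qquad r\le1.$$
In particular, the origin is regular.
\end{corollary}

\begin{proof}
Apply Proposition \ref{one} successively to $u_{0,\rho^j}$, with $\beta=\rho^{j\alpha_2}\beta_0$. This is allowed because $2\alpha_2\le1$. The directions and the shifts converge geometrically. The limiting shift is $0$, by $u(0,0)=0$ and Lemma \ref{growth}(i).
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}(ii).}
Let $z_0$ be regular. For some small $r$ and some $\nu$, we have $|u_{z_0,r}-q^+_{\nu,0}|\le\beta_0/2$ in $Q_1$. By continuity, Corollary \ref{flat} applies to $u_{z,r}$ for all $z\in\Gamma$ near $z_0$. These points are therefore regular.

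The expansion in the corollary and Lemma \ref{growth}(i) give, for small $|x|$,
$$u_{z,r}(x,0)>0\ \text{ if }x\cdot\bar\nu(z)>C|x|^{1+\alpha_2/2},\qquad
u_{z,r}(x,0)=0\ \text{ if }x\cdot\bar\nu(z)<-C|x|^{1+\alpha_2/2}.$$
All the vectors $\bar\nu(z)$ are close to $\nu$. Hence each section $\Gamma_t$ is, near the point, a graph in the direction $\nu$. It satisfies a uniform pointwise $C^{1,\alpha_2/2}$ estimate at each of its points, so it is a $C^{1,\alpha_2/2}$ graph. \qed

\medskip
\noindent{\bf Proof of Proposition \ref{two}.}
Take counterexamples with $\beta_k\le\eta_k\to0$ and $\nu=e_n$. Then $a_k\to0$, and the directions $e$ in Definition 5.1 tend to $\pm e_n$. Define $v_k$, $F_k$ and $\tilde F$ by \eqref{lin}, now on all of $Q_1$. We split the proof into three steps.

\smallskip
\noindent{\it Step 1: the limit vanishes on the plane.}
We have $|v_k|\le1$ and $\Pm v_k\ge-C\beta_k$. Since $u_k>0$ wherever $v_k>0$, we also have $\Pp v_k^+\le C\beta_k$. As before, $v_k\ge-C|x_n-a_k|$ in $Q_{3/4}$. By Lemma \ref{time}, $0\le\partial_tv_k\le C$ there.

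Fix a small $r$ and a point $\bar x\in\overline{B_{1/2}}\cap\{x_n=0\}$. There are zeros $(x_k,-\eta_k)$ of $u_k$ with $x_k\to\bar x$, and $v_k\le0$ at these points. The function $v_k+Cr$ is nonnegative in $Q_{2r}(x_k,-\eta_k)$. By \eqref{har},
$$v_k(\cdot,-\eta_k-r^2)\le Cr\quad\text{in }B_{r/2}(x_k).$$
The bounds on $\partial_tv_k$ then give $v_k\le C(r+\eta_k)$ in $B_{r/2}(x_k)\times(-\frac14,0]$.

Consequently, a subsequence of $v_k$ converges uniformly in $Q_{1/2}$ to a function $v$ which vanishes on $\{x_n=0\}$. It satisfies $v_t\ge\tilde F(D^2v)$ in $Q_{1/2}$, with equality off the plane. Let $P_\pm=x_n(m_\pm+\zeta_\pm\cdot x)$ be the polynomials which Lemma \ref{bdry} gives on the two sides $\pm x_n>0$.

\smallskip
\noindent{\it Step 2: $m_+=m_-$.}
The limit of $r^{-1}v(rx,r^2t)$ is a supersolution of $w_t=\M^-(D^2w)$. Such a function cannot have a convex corner, so $m_+\le m_-$.

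Suppose that $m_+<m_-$, and put
$$I_k=\Big[a_k-\frac{\beta_km_-}{2c_k},\ a_k-\frac{\beta_km_+}{2c_k}\Big].$$
For fixed $r$ and large $k$, we have $u_k\le c_k\dist(x_n,I_k)^2+C\beta_kr^2$ in $Q_r$. Choose $r$ so small that $r\ll m_--m_+$. Lemma \ref{wall}, rescaled to $Q_r$, moves the endpoints of $I_k$ by at most $C\beta_kr$. So $u_k$ vanishes in $Q_{r/2}$ on a slab of positive width.

The origin is not interior to this slab. Replace $u_k$ by $0$ on the side of the slab opposite to the origin. The result is a normalized solution in $Q_{r/2}$ which agrees with $u_k$ near the origin. It lies within $C\beta_k$ of a profile $q^+$. By Corollary \ref{flat} the origin is regular for large $k$, contrary to our assumption. Thus $m_+=m_-=:m$.

\smallskip
\noindent{\it Step 3: $\zeta_+=\zeta_-$.}
As $r\to0$, the functions $r^{-2}(v(rx,r^2t)-mrx_n)$ converge to a supersolution of $w_t=\M^-(D^2w)$. This limit equals $x_n\,\zeta_\pm\cdot x$ for $\pm x_n\ge0$. It has no convex corner, so $(\zeta_+-\zeta_-)\cdot x\le0$ on the whole plane $\{x_n=0\}$. Hence the tangential parts of $\zeta_+$ and $\zeta_-$ agree. The normal parts agree too, by $\tilde F(D^2P_\pm)=0$ and ellipticity.

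Thus $P_+=P_-$, and we reach a contradiction from \eqref{square} as before. \qed

\section{\large Singular Points: Dichotomy Theorem}

The objective of this section is Theorem \ref{main}(iii). We say that $U$ \emph{dominates $u$ with parameters $(r,\varrho)$} if
$$U(x,t)\ge u(x+\xi,t)\quad\text{for all }(x,t)\in Q_r\text{ and }|\xi|\le\varrho.$$
Let $\eta$ be the constant of Proposition \ref{two}. The next lemma shows that $\varrho$ can be enlarged at each scale at which the solution is not $\eta$-divided.

\begin{lemma}\label{gain}
There is a universal $\kappa\in(0,\min(\eta,c_0)]$ with the following property. Let $u\in\cS(\kappa)$ have a singular point at the origin, and suppose that $u$ is not $\eta$-divided. Let $U$ be a continuous supersolution of $U_t=G$ in $Q_{1/(2\kappa)}$ which dominates $u$ with parameters $(1/(2\kappa),\varrho)$, where $0<\varrho\le\kappa$. Then $U$ dominates $u$ with parameters $(\kappa,(1+\kappa)\varrho)$.
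\end{lemma}

\begin{proof}
Take counterexamples $u_k,U_k,\varrho_k$ with $\kappa_k\to0$. We may assume that $u_k$ converges to a global solution $v$. Put
$$w_k=\frac{U_k-u_k}{\varrho_k},\qquad w(z)=\liminf_{k\to\infty,\ z'\to z}w_k(z')\in[0,\infty].$$
The gradients converge locally uniformly. Hence domination gives $w_k\ge|Dv|-o(1)$ locally uniformly, and $w\ge|Dv|$.

For a unit vector $e$, apply Proposition \ref{key}(ii) with $\xi=\varrho_ke$ and $\gamma=\kappa_k\varrho_k$. We have $(U_k-u_k^{\gamma,\xi})/\varrho_k=w_k-v_e+o(1)$. By the stability of supersolutions,
\begin{equation}\label{super}
\begin{gathered}
\min(w-v_e,1)\ \text{ is a nonnegative supersolution of }\ \phi_t=\M^-(D^2\phi)\\
\text{near every point which has a fixed neighborhood on which $u_k>0$ for large $k$.}
\end{gathered}
\end{equation}
The first two steps below hold along every subsequence.

\smallskip
\noindent{\it Step 1: for each $r\in(0,1]$ there is a point of $\overline{Q_r}\cap\{v>0\}$ at which $w=|Dv|$.}
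By scaling, it suffices to take $r=1$. If there is no such point, then $w\ge|Dv|+m$ on $\overline{Q_1}\cap\{v\ge\theta/2\}$, for some $m\in(0,1)$. For $|\xi|\le(1+\delta)\varrho_k$ and large $k$, it follows that
$$\frac{U_k-u_k(\cdot+\xi,\cdot)}{\varrho_k}\ge\begin{cases}-C\delta&\text{in }Q_1,\\ m/2-C\delta&\text{in }Q_1\cap\{u_k\ge\theta\}.\end{cases}$$
If $\delta$ is small compared with $m$, Lemma \ref{trans} applies with $\gamma=m\varrho_k/(4C_0)$. Thus $U_k$ dominates $u_k$ with parameters $(\frac12,(1+\delta)\varrho_k)$ for large $k$. This contradicts the choice of the sequence.

\smallskip
\noindent{\it Step 2: $v=q_{e,0}$ for some $e$, and $w=v_e$ on $\{x\cdot e>0,\ t<0\}$.}
Let $(x_1,t_1)$ be a point given by Step 1. Choose a unit vector $e$ with $v_e(x_1)=|Dv(x_1)|$, and let $D$ be the component of $\{v>0\}$ containing $x_1$. By \eqref{super} and the strong minimum principle,
$$w=v_e\quad\text{on }D\times(-\infty,t_1).$$
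Since $w\ge|Dv|$, we get $Dv=|Dv|e$ in $D$. So $v$ is locally a function of $x\cdot e$, and the equation gives $D^2v=2c(e)e\otimes e$ in $D$. On $\partial D$, which is not empty, both $v$ and $Dv$ vanish. Therefore $D=\{x\cdot e>a\}$ for some $a$, and $v=q^+_{e,a}$ in $D$.

The function $v\mathbf 1_{\{x\cdot e<a\}}$ is a global solution vanishing on a half-space, so Lemma \ref{half} applies to it. Hence $\{v=0\}$ is a half-space, a slab or a hyperplane, and the origin lies on its boundary.

In the first two cases, $v$ coincides near the origin with a profile $q^+$. Corollary \ref{flat} then makes the origin regular for $u_k$ when $k$ is large, which is excluded. So $v=q_{e,0}$.

Finally, let $r\to0$ in Step 1. One of the two half-spaces contains points $(x_1,t_1)$ as above with $t_1$ arbitrarily close to $0$. After replacing $e$ by $-e$ if necessary, this proves the claim.

\smallskip
\noindent{\it Step 3: conclusion.}
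For large $k$ we now have $|u_k-q_{e,0}|\le\eta$ in $Q_1$. But $u_k$ is not $\eta$-divided, and it is nondecreasing in $t$. After passing to a subsequence, there is therefore a point $\bar x$ with $\bar x\cdot e=0$ such that
$$u_k>0\quad\text{in }Z=B_{\eta/2}(\bar x)\times(-\eta,0).$$
Apply Step 2 along this subsequence. The supersolution in \eqref{super} vanishes on one half of $Z$, and hence on all of $Z$. On the other half, however, $w-v_e\ge2|Dv|>0$. This contradiction completes the proof.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}(iii).}
Choose $r_0$ so small that \eqref{enter} holds with $\varepsilon=\kappa$ and that \eqref{cone} holds. Let $z\in E\cap\Sigma$, $\bar u=u_{z,r_0}$ and $U_s=\bar u(\cdot,\cdot+s)$. It suffices to find a universal $\varepsilon_0\in(0,1)$ and a constant $c_E'>0$ such that, for all small $s$ and uniformly in $z$,
\begin{equation}\label{goal}
U_s(x,0)>0\quad\text{for }|x|<c_E's^{1-\varepsilon_0}.
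\end{equation}

Fix an integer $\ell$ with $\rho^\ell\le\kappa^2$, and put $\varepsilon_1=\alpha_2/8$. Given $s$, define $N$ by
$$\rho^{N+1}<s^{1-\varepsilon_1}\le\rho^N.$$
Let $u_j=\bar u_{0,\rho^j}$, which belongs to $\cS(\kappa)$. Let $J$ be the set of integers $j\in[\ell,N)$ for which $u_j$ is not $\eta$-divided.

\smallskip
\noindent{\it Case 1: $|J|\ge\alpha_2N/6$.}
Select at least $|J|/\ell$ elements of $J$ at mutual distance at least $\ell$. By \eqref{cone}, $U_s$ dominates $\bar u$ with parameters $(\frac12,c_Es)$.

We apply Lemma \ref{gain} at the selected scales, in increasing order of $j$. At scale $\rho^j$ it needs domination on the cylinder of radius $\rho^j/(2\kappa)$. It returns domination on the cylinder of radius $\kappa\rho^j\ge\rho^{j+\ell}/(2\kappa)$, with $\varrho$ multiplied by $1+\kappa$. We never let $\varrho$ exceed $\kappa\rho^N$. In the end, $U_s$ dominates $\bar u$ with parameters $(\kappa\rho^N,\varrho)$, where
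$$\varrho=\min\big\{\kappa\rho^N,\ (1+\kappa)^{\alpha_2N/(6\ell)}c_Es\big\}.$$
Since $0\in\partial\{\bar u(\cdot,0)>0\}$, we have $U_s(\cdot,0)>0$ in $B_\varrho$. As $N$ is comparable to $\log(1/s)$, this gives \eqref{goal}.

\smallskip
\noindent{\it Case 2: $|J|<\alpha_2N/6$.}
Put
$$\omega_j=\max\Big\{\inf_{\nu,a}\sup_{Q_1}|u_j-q_{\nu,a}|,\ \kappa\rho^{j/2}\Big\}.$$
The constant $L$ of $u_j$ is at most $\kappa^2\rho^j\le\omega_j^2$. We have $\omega_\ell\le C$, and $\omega_{j+1}\le\rho^{-2}\omega_j$ for every $j$. If $j\in[\ell,N)\setminus J$, then $\omega_j\le\eta$, and Proposition \ref{two} gives $\omega_{j+1}\le\rho^{\alpha_2}\omega_j$. Hence
$$\omega_N\le C\rho^{\alpha_2N-(2+\alpha_2)|J|}\le C\rho^{\alpha_2N/2}.$$

The zeros of $\bar u(\cdot,0)$ in $B_{\rho^N}$ therefore lie in a slab of width
$$C\rho^N\sqrt{\omega_N}\le Cs^{(1-\varepsilon_1)(1+\alpha_2/4)}=o(s).$$
Suppose that $U_s(x,0)=0$ for some $|x|<\rho^N/2$. By \eqref{cone}, $\bar u(\cdot,0)$ would vanish on $B_{c_Es}(x)$. For small $s$ this ball does not fit in the slab. So \eqref{goal} holds in this case too.

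\smallskip
Inequality \eqref{clear} follows for any $\alpha$ with $1+\alpha\le1/(1-\varepsilon_0)$. We fix such an $\alpha>0$ with $\alpha\le\alpha_2/2$. The proof of Theorem \ref{main} is complete. \qed

\section{\large Size of the Singular Set}

For parts (ii) and (iii) of Theorem \ref{size} we need two more lemmas.

\begin{lemma}\label{convex}
If $n=2$ or $F$ is convex, then every global solution $v$ is convex.
\end{lemma}

\begin{proof}
By Lemmas \ref{c2a} and \ref{growth}, $D^2v$ is bounded in $\{v>0\}$. Suppose that $\inf v_{ee}=-m<0$ there, for some unit vector $e$. Rescale about the points of a minimizing sequence by their distances to $\{v=0\}$. The rescalings converge in $C^2_{\rm loc}(B_1)$. In the limit we get a global solution $\bar v$ with $\bar v_{ee}(0)=-m$, and with $\bar v_{ee}\ge-m$ in $\{\bar v>0\}$.

The origin is not a minimum point of $\bar v$, so $\bar v(0)>0$. By Lemma \ref{c2a}, $\bar v_{ee}=-m$ on the component of $\{\bar v>0\}$ containing it. Along the line $\R e$, the function $\bar v$ must then reach zero with nonzero slope. This is impossible, since $\bar v$ is nonnegative and $C^1$.

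Thus $v_{ee}\ge0$ in $\{v>0\}$. As $Dv=0$ elsewhere, $v$ is convex.
\end{proof}

\begin{lemma}\label{thin}
For every $\delta>0$ there is $\varepsilon>0$ with the following property. Let $u\in\cS(\varepsilon)$ have a singular point at the origin, and suppose that $n=2$ or that $G(0,0,0,\cdot)$ is convex. Then the zeros of $u(\cdot,0)$ in $B_1$ lie within distance $\delta$ of a hyperplane.
\end{lemma}

\begin{proof}
Otherwise, by compactness, counterexamples $u_k$ converge to a convex global solution $v$ whose zero set $Z$ lies in no hyperplane. Then $Z$ is convex, has nonempty interior, and $0\in\partial Z$.

Let $v_0$ be a blow-up of $v$ at $0$, and let $\mathcal C\ne\R^n$ be the closed tangent cone of $Z$ at $0$. The convex function $v_0$ vanishes on $\mathcal C$ and solves $F(D^2v_0)=0$ outside $\mathcal C$. As $F(0)\ne0$, it cannot vanish on an open set outside $\mathcal C$. Hence $\{v_0=0\}=\mathcal C$.

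Let $-e\in\partial\mathcal C$ be a unit vector. By convexity, $\partial_ev_0\ge0$. The complement of $\mathcal C$ is connected, so $\partial_ev_0$ is either zero or positive there.

Suppose that it is positive. Apply Lemma \ref{trans} with $U=v_0(\cdot+se)$, as in the proof of \eqref{cone}. For small $s$ and $\xi$ we get $v_0(x+se)\ge v_0(x+\xi)$ in $B_{1/2}$. Taking $x=-se$ shows that $-e$ is interior to $\mathcal C$, which is false.

Thus $\mathcal C$ is invariant under translation along every vector of $\partial\mathcal C$, and so it is a half-space. By Lemma \ref{half}, $v_0$ is a profile $q^+_{\nu,0}$. By Corollary \ref{flat}, the origin is regular for $u_k$ when $k$ is large. This is a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{size}.}
The statement on $\mathcal H^{n-1}(\Gamma_t)$ is the coarea formula for the locally Lipschitz function $\tau$.

The set $\Sigma$ is a countable union of compact sets of small diameter. Let $S\subset\R^n$ be the projection of one of them. Applying \eqref{clear} at each of two points gives
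\begin{equation}\label{pair}
|\tau(x)-\tau(x')|\le C_S|x-x'|^{1+\alpha},\qquad x,x'\in S.
\end{equation}

We first show that $\dim_{\mathcal H}S\le n-1$ in cases (ii) and (iii). Fix $\delta>0$. Let $B$ be a closed ball of small radius $r$ which meets $S$, and let $x_0$ minimize $\tau$ on $S\cap B$. Every point of $S\cap B$ is then a zero of $u(\cdot,\tau(x_0))$. By \eqref{enter} and Lemma \ref{thin}, $S\cap B$ lies within $3\delta r$ of a hyperplane. It is therefore covered by $C\delta^{1-n}$ balls of radius $\delta r$. Iterating this, we find
$$\dim_{\mathcal H}S\le n-1+\frac{\log C}{\log(1/\delta)},$$
and we let $\delta\to0$.

Now let $m>\dim_{\mathcal H}S$. Cover $S$ by balls $B_i$ of radii $r_i$, with $\sum r_i^m$ as small as we wish. By \eqref{pair}, $\tau(S\cap B_i)$ lies in an interval $I_i$ of length at most $4C_Sr_i^{1+\alpha}$. This shows that $\dim_{\mathcal H}\tau(S)\le m/(1+\alpha)$. Letting $m\downarrow1$ gives (ii).

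If $m>1+\alpha$, we also have
$$\int_0^T\sum_{i:\,t\in I_i}r_i^{m-1-\alpha}\,dt\le4C_S\sum_ir_i^m.$$
By Fatou's lemma, $\mathcal H^{m-1-\alpha}(S\cap\{\tau=t\})=0$ for almost every $t$. Letting $m\downarrow n$ gives (i), and letting $m\downarrow n-1$ gives (iii). \qed

\medskip
The same argument applies to stationary problems, with a constant running reward in place of time. In the plane it gives generic regularity, in the spirit of \cite{Mo}, for all uniformly elliptic operators satisfying (A2).

\begin{theorem}
Let $G$ satisfy {\rm(A1)} and {\rm(A2)} on $O$, with $G(x,0,0,0)+s<0$ for $s\in(0,1)$. Let $u^s(x)$ be continuous in $(x,s)$, locally Lipschitz in $x$ and nondecreasing in $s$. Suppose that
$$\min\{u^s,\ -G(x,u^s,Du^s,D^2u^s)-s\}=0\quad\text{in }O.$$
Then Theorem \ref{size} holds for the free boundaries $O\cap\partial\{u^s>0\}$, with $s$ in place of $t$ and $G$ in place of $H$.
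\end{theorem}

\begin{proof}
At a free boundary point $x_0$ of $u^{s_0}$, regard $u=u^{s_0}$ as a time-independent solution for the operator $G+s_0$. Put $U_s=u^{s_0+s}$. Sections 4 and 6 use only two facts about $U_s$: that it is a supersolution, and that \eqref{speed} holds. The first is clear.

For the second, note that $U_s$ is a supersolution with the strict margin $s$. This margin adds $s$ to the right side of \eqref{final} below, so $\Pm(U_s-u)\ge s$ in $\{u>0\}$. After rescaling, each point $x_1\in B_1$ with $u(x_1)\ge\theta$ is the center of a ball of universal radius $r$ contained in $\{u>0\}$. Comparison on this ball with a small multiple of $s(r^2-|x-x_1|^2)$ gives \eqref{speed}.

Put $\tau(x)=\inf\{s:u^s(x)>0\}$. As before, $\tau(x_0)=s_0$ and $\tau(x)\le s_0+C_E|x-x_0|$ for $x$ near $x_0$. If $x_0$ is singular, then \eqref{clear} holds. The constants are locally uniform in $(x_0,s_0)$. The set of free boundary pairs $(x_0,s_0)$ is relatively closed by Lemma \ref{growth}(i), and so is the set of singular pairs, by Corollary \ref{flat}. Together with Lemma \ref{thin}, these are the only facts used in the proof of Theorem \ref{size}.
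\end{proof}

\section{\large Appendix I: The Estimate for Sup-Convolutions}

\noindent{\bf Proof of Proposition \ref{key}.}
Let a smooth function $\varphi$ touch $w=U-u^{\gamma,\xi}$ from below at $(\bar x,\bar t)$. Let $\bar y$ be a maximizer in the definition of $u^{\gamma,\xi}(\bar x,\bar t)$. Put $p=(\bar y-\bar x-\xi)/\gamma$, so that $|p|\le2A$. The function
$$u(y,t)-(U-\varphi)(x,t)-\frac{|y-x-\xi|^2}{2\gamma}$$
has a local maximum at $(\bar y,\bar x,\bar t)$.

We apply the parabolic theorem on sums \cite[Theorem 8.3]{CIL}. Its boundedness hypothesis follows from the two differential inequalities. We obtain $a\in\R$ and symmetric matrices $X,Y$ with the following properties. The triple $(a,p,X)$ is a limiting superjet of $u$ at $(\bar y,\bar t)$. The triple $(a,p,Y)$ is a limiting subjet of $U-\varphi$ at $(\bar x,\bar t)$. Moreover,
\begin{equation}\label{mat}
X\ge-\frac3\gamma I,\qquad Xe\cdot e-Ye'\cdot e'\le\frac3\gamma|e-e'|^2\quad\text{for all }e,e'\in\R^n.
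\end{equation}
In particular, $X\le Y$.

We need more than this. Let $e'$ be a unit eigenvector of $X$ whose eigenvalue $\mu$ satisfies $|\mu|=\|X\|$. Take $e=(1+\gamma\mu/6)e'$ in \eqref{mat}. Since $\gamma\mu\ge-3$,
$$Ye'\cdot e'\ge\mu+\gamma\mu^2\Big(\frac14+\frac{\gamma\mu}{36}\Big)\ge\mu+\frac{\gamma\mu^2}6.$$
Hence
\begin{equation}\label{trace}
\tr(Y-X)\ge\frac\gamma6\|X\|^2.
\end{equation}

The two viscosity inequalities are
$$a\le G(\bar y,u(\bar y,\bar t),p,X),\qquad a+\varphi_t\ge G(\bar x,U(\bar x,\bar t),p+D\varphi,Y+D^2\varphi).$$
We subtract them, and use (A1), (A2) and \eqref{trace}. We also use $|\bar x-\bar y|\le|\xi|+2A\gamma$ and $|U(\bar x,\bar t)-u(\bar y,\bar t)|\le|w|+2A^2\gamma$. This gives, at $(\bar x,\bar t)$,
\begin{equation}\label{final}
\Pm\varphi\ge\frac{\lambda\gamma}6\|X\|^2-L(|\xi|+2A\gamma)(1+\|X\|)-2LA^2\gamma.
\end{equation}

If $L|\xi|=0$, the right side is at least $-C_{A,L}\gamma$, whatever $X$ is. This proves (i).

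Under the hypotheses of (ii) we have $a\ge0$, because $u$ is nondecreasing in $t$. Therefore
$$0\le G(\bar y,u(\bar y,\bar t),p,X)\le-\tfrac12+n\Lambda\|X\|.$$
So $\|X\|\ge1/(2n\Lambda)$, and $1+\|X\|\le C\|X\|^2$. The right side of \eqref{final} is then at least
$$\gamma\|X\|^2\Big(\frac\lambda6-CL\big(|\xi|/\gamma+A+A^2\big)\Big).$$
This is at least $c_*\gamma$ when $c_*$ is small enough, which proves (ii). \qed

\section{\large Appendix II: Complement to Section 2}

\noindent{\bf Proof of Lemma \ref{bdry}.}
Here $L=0$. We use Krylov's boundary estimate \cite{Kr}; see also \cite{Wa}. It states the following. If a bounded $\phi$ satisfies $\Pp\phi\le0\le\Pm\phi$ in a half cylinder and vanishes continuously on the flat face, then on smaller half cylinders $|\phi|\le C\sup|\phi|\,x_n$. Moreover, for some $a$ with $|a|\le C\sup|\phi|$,
$$|\phi-ax_n|\le C\sup|\phi|\,r^{1+\alpha_1}\quad\text{in }Q_r\cap\{x_n\ge0\}.$$

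Differences of $w$ in $t$ and in the tangential variables $x'$ belong to this class. By the usual iteration of H\"older estimates for difference quotients \cite[Section 5.3]{CC}, the derivatives $w_t$ and $w_i$, $i<n$, are bounded near the origin and belong to the same class. Thus $|w_t|\le Cr$ and $|w_i-\zeta_ix_n|\le Cr^{1+\alpha_1}$ in $Q_r\cap\{x_n\ge0\}$, for suitable $\zeta_i$.

Choose $\zeta_n$ so that $F(D^2(x_n\zeta\cdot x))=0$. Put $\tilde w=w-x_n\zeta\cdot x$ and $g(x_n)=\tilde w(x_ne_n,0)$. Then $\Pp\tilde w\le0\le\Pm\tilde w$. For small $r$, on the box $\{|x'|\le r,\ 0\le x_n\le r,\ -r^2\le t\le0\}$,
$$|\tilde w-g|\le\epsilon:=Cr^{2+\alpha_1}.$$

Let $l(x_n)=x_ng(r)/r$. For a large universal $K$, the function
$$\pm(\tilde w-l)-3\epsilon\frac{|x'|^2-t}{r^2}+K\epsilon\frac{x_n^2}{r^2}$$
is a strict subsolution in the box, so its maximum is on the parabolic boundary. At a point of the lateral or bottom face it is smaller than at $(x_ne_n,0)$. Hence the maximum is attained where $x_n\in\{0,r\}$. It follows that $|g-l|\le(K+1)\epsilon$ on $[0,r]$.

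The slopes $g(r)/r$ therefore converge to some $m$, with an error at most $Cr^{1+\alpha_1}$. The polynomial $P=x_n(m+\zeta\cdot x)$ has the required properties. \qed

\end{document}
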